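\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,url}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Curv}{\operatorname{Curv}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\begin{center}
{\LARGE\bf Symplectic packing by arbitrary shapes\\[2mm]
for complete intersections}
\end{center}
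\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\small
Let $V\subset\R^{2n}$, $n\geq 2$, be any compact set with connected
complement, and let $v$ be any number greater than its volume. We prove that
$V$ embeds symplectically into every $n$-dimensional smooth complete
intersection of sufficiently large degree whose symplectic form is scaled to
have volume $v$. The ambient projective manifold is arbitrary, and the bound on
the degree does not depend on it. Thus, in the limit of large degree, volume is
the only obstruction to symplectic packing by any given shape, in every
dimension. The main step is to embed $V$, with arbitrarily small loss of
volume, into the product of a surface of high genus and a cube. It follows in
particular that the boundary of any star-shaped domain has concave fillings of
arbitrarily small volume.
\end{abstract}

{\small\tableofcontents}

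\section{Introduction}

How much of a closed symplectic manifold can be filled by a rescaled copy of a
given subset of $\R^{2n}$? Gromov \cite{Gr} showed that the answer is not always
dictated by the volume. For unions of balls and for ellipsoids the question can
be translated, by blowing up, into a question about cohomology classes of
symplectic forms \cite{MP}. This has led to many situations in which the volume
is the only obstruction, see e.g.\ \cite{Bi1,BH,LMS}. In particular, Entov and
Verbitsky \cite{EV1,EV2} proved that this is so for all packings of K\"ahler tori
and irreducible hyperk\"ahler manifolds by balls and ellipsoids.

There is no such translation for a general shape, whose boundary may carry an
arbitrarily complicated characteristic flow. Packings by arbitrary shapes are
considered in \cite{EV1}, where it is shown that the fraction of a torus which a
shape (with $H^2=0$) can fill is the same for all irrational K\"ahler forms. That
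argument does not compute the fraction, except for special shapes such as
products of balls. It leaves open whether there is a natural class of closed
manifolds in which the shape of a domain plays no role.

In this paper we show that complete intersections of large degree form such a
class, in the asymptotic sense. {\bf A single copy of any compact set of positive
volume with connected complement fills almost all of every complete intersection
of sufficiently large degree.} No convexity, symmetry or regularity of the set is
assumed.

The proof has three parts. First we embed a given set $V$, almost without loss of
volume, into a product $S\times B$ of a surface of high genus and a cube. To do
so we place $V$ in a standard box and drain the unused volume of the box through
one long thin tube which avoids $V$. {\bf The point is that, seen from outside,
the drained box is described by a single function of $2n-2$ variables, whose
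integral is close to the volume of $V$.} Handles attached to the base allow us to
replace this function by its average. Next we show that the high genus can be
produced from genus two if the second factor is large. Finally, by induction on
the dimension, we find a region of almost full volume in a complete intersection
which is made of a curve of genus at least two and a very large ball.

Several ideas are borrowed from earlier work. The relation between commutators of
Hamiltonian diffeomorphisms and fibrations of small area over surfaces of positive
genus appears in the papers of Entov \cite{En} and Lalonde \cite{La}. That a
handle destroys non-squeezing is the basis of Guth's embeddings \cite{Gu}. Edtmair
\cite{Ed} used the algebraic structure of Hamiltonian groups to fill any compact
connected symplectic $4$-manifold with smooth boundary by a thin ellipsoid; there
the target is arbitrary and the domain is special. Closest to ours in method is the recent
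solution \cite{OAI} of the Siegel--Yao conjecture on packings of a ball by balls.
It combines degenerations to curves of positive genus with a commutator on a
handle, and its embedding step is a rearrangement of convex functions of toric
moments. We do not use its results. Our tube is built by symplectic folding
\cite{LM,Sch}, and the removal of volume through it is in the spirit of the plugs
of \cite{ABHS}.

When $V$ is a ball and the ambient space is $\C P^{n+1}$, our theorem for
hypersurfaces already follows from \cite{MP} and Ito's bounds on Seshadri constants
\cite{It}. For surfaces of degree at least $4$ in $\C P^3$, full fillings by equal
balls follow from a recent theorem of Cao, reported in \cite{MS}. For a general
projective manifold with a very ample class, Kaveh \cite{Kav} showed that the Gromov
width is at least $1$. We know of no earlier volume-filling result that applies to
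all shapes.

\section{Preliminaries}
\label{sec:prelim}

\noindent{\bf Shapes and volumes.}
The volume of a $2n$-dimensional symplectic manifold is $\Vol=\int\omega^n/n!$.
We write $\omega_0=\sum dx_i\wedge dy_i$ and
$\lambda_0=\frac12\sum(x_idy_i-y_idx_i)$ on a Euclidean space of any even
dimension. The {\bf ball of capacity $R$} is $\{\pi|z|^2\leq R\}$. All cubes have
edges parallel to the coordinate axes.

A {\bf shape} is a compact set $V\subset\R^{2n}$ with connected complement. It
may be disconnected, and it may have measure zero. A symplectic embedding of a
compact set means a symplectic embedding of an open neighborhood of it. Following
\cite{EV1}, for $\Vol(V)>0$ we set
\[
\nu(M,\omega,V):=\sup_\lambda\frac{\Vol(V,\lambda\omega_0)}{\Vol(M,\omega)},
\]
where the supremum is over those $\lambda>0$ for which $(V,\lambda\omega_0)$
embeds symplectically into $(M,\omega)$.

A family of open cubes of a cubical grid is {\bf face-connected} if any two of its
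members are joined by a chain of members in which consecutive cubes share a face of
codimension one. The cubes of a grid that meet a given connected open set form a
face-connected family.

\bigskip
\noindent{\bf Complete intersections.}
Let $N$ be a connected complex projective manifold and $L$ a very ample line bundle
on it. A {\bf complete intersection of multidegree $(k_1,\dots,k_c)$} is the common
zero set $X\subset N$ of sections of $L^{k_1},\dots,L^{k_c}$, cut out transversally.
We call $k(X):=k_1\cdots k_c$ its {\bf relative degree}. If $n=\dim_\C X\geq1$, then
$X$ is connected. Unless stated otherwise, $X$ carries a K\"ahler form in the class
$c_1(L)|_X$, so that
\[
n!\,\Vol(X)=\deg X=k(X)\deg N\geq k(X).
\]
Fix a section $s_\infty$ of $L$ with smooth zero divisor $Z$. We call $X$
{\bf generic} if it is transversal to $Z$, and then put $X^\circ:=X\setminus Z$.

\begin{lemma}\label{lem:unique}
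Fix $N$, $L$, $Z$ and the multidegree. Up to symplectomorphism, $X$ depends neither
on the equations nor on the K\"ahler form. The same holds for $X^\circ$, if $X$ is
generic.
\end{lemma}

\begin{proof}
The admissible tuples of equations form a connected Zariski open set, and the
K\"ahler forms in a class form a convex set. By Ehresmann's lemma, any two choices are
thus joined by a path of cohomologous symplectic forms on one manifold, and Moser's
theorem \cite{Mo} applies. In the generic case $X\cap Z$ stays symplectic along the
path. Moser's theorem then turns it into an isotopy of closed symplectic submanifolds
for a fixed form, which is induced by an ambient symplectic isotopy
\cite[Prop.~4]{Au}.
\end{proof}

\section{Main results}

\subsection{Packing of complete intersections by arbitrary shapes}

\begin{theorem}\label{thm:main}
Let $V\subset\R^{2n}$, $n\geq2$, be a shape and let $v>\Vol(V)$. There is a number
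$d=d(V,v)$ with the following property. Let $X$ be an $n$-dimensional complete
intersection, in any $(N,L)$, with $k(X)\geq d$. Let $\omega$ be a K\"ahler form on $X$
whose class is proportional to $c_1(L)|_X$, with $\Vol(X,\omega)\geq v$. Then $V$ embeds
symplectically into $(X,\omega)$.

In particular, if $\Vol(V)>0$, then $\nu(X,\omega,V)\to1$ as $k(X)\to\infty$,
uniformly in $(N,L)$.
\end{theorem}

For the proof see Section~\ref{sec:mainproof}.

For example, a given shape of positive volume fills $99\%$ of every $n$-dimensional
complete intersection in a projective space, apart from finitely many
symplectomorphism types. The theorem applies to any finite disjoint union of
polydisks, convex bodies or star-shaped domains. It also applies to any closed
Lagrangian submanifold of $\R^{2n}$, however large: such a submanifold embeds, with a
neighborhood, into all complete intersections of volume $1$ and large relative degree.

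\begin{corollary}\label{cor:caps}
Let $V\subset\R^{2n}$, $n\geq2$, be a compact domain with smooth connected boundary.
For any $\epsilon>0$ there is a closed simply connected symplectic manifold containing
$V$ in which the complement of $V$ has volume less than $\epsilon$. In particular,
every contact form defining the standard contact structure on $S^{2n-1}$ has concave
fillings of arbitrarily small volume.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to hypersurfaces in $\C P^{n+1}$. The contact forms in
question are the restrictions of $\lambda_0$ to boundaries of star-shaped domains.
\end{proof}

\begin{corollary}\label{cor:HZ}
Fix $n\geq2$. As $k(X)\to\infty$, the Gromov width $w$ and the Hofer--Zehnder capacity
$c_{HZ}$ of an $n$-dimensional complete intersection satisfy
\[
\frac{w(X)^n}{\deg X}\longrightarrow1,\qquad
\frac{c_{HZ}(X)^n}{\deg X}\longrightarrow\infty .
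\]
\end{corollary}

\begin{proof}
For the first claim take $V$ to be a ball. For the second, recall that $c_{HZ}$ of a
star-shaped domain $V$ is at least the least period $T$ of a closed Reeb orbit on
$\partial V$, and that $T^n/\Vol(V)$ can be arbitrarily large \cite{ABHS,Sa}.
\end{proof}

\begin{remark}
The condition on the complement of $V$ cannot be dropped. A round $3$-sphere has
measure zero, but in a simply connected minimal symplectic $4$-manifold it bounds a
standard ball of the same radius \cite{Gr,McD}.
\end{remark}

\subsection{Packing of products}

The same method applies to a class of manifolds that need not be K\"ahler.

\begin{theorem}\label{thm:product}
Let $(\Sigma,\sigma)$ be a closed connected surface of genus at least $2$, and let
$(Y,\omega_Y)$ be a connected symplectic manifold of finite volume and dimension
$2n-2\geq2$. For any shape $V\subset\R^{2n}$ of positive volume,
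\[
\lim_{a\to0}\nu(\Sigma\times Y,\ a\sigma\oplus\omega_Y,\ V)=1.
\]
\end{theorem}

For the proof see Section~\ref{sec:productproof}. In genus $0$ the claim is false, by
the non-squeezing theorem.

\begin{remark}
Our results are asymptotic: the degree needed depends on $V$ and on the fraction to be
filled. The argument also requires genus at least $2$, so it gives nothing for tori or
hyperk\"ahler manifolds. In particular, it does not decide whether rational tori are fully
packed by polydisks \cite[Question~3.4]{EV1}.
\end{remark}

\begin{question}
Let $V$ be a domain with smooth connected boundary. Is $\nu(X,\omega,V)$ equal to $1$ once
$k(X)$ is large enough?
\end{question}

\section{Products with a surface}

The proof of Theorem~\ref{thm:main} rests on three statements. The first one removes the
shape from the problem.

\begin{theorem}\label{thm:surface}
Let $V\subset\R^{2n}$, $n\geq2$, be a shape and let $v>\Vol(V)$. There exist a compact
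connected surface $S$ with non-empty boundary, equipped with an area form, and an open cube
$B\subset\R^{2n-2}$, such that $\Area(S)\Vol(B)<v$ and $V$ embeds symplectically into
$\Int S\times B$.
\end{theorem}

We have no useful bound on the genus of $S$. The second statement makes this harmless.

\begin{proposition}\label{prop:cover}
Let $b_1,\dots,b_r$ be a face-connected family of open cubes of a grid in $\R^{2n-2}$, and
let $G$ be the interior of $\bigcup\overline{b}_i$. Let
$\Sigma_0,\Sigma_1,\dots,\Sigma_r$ be connected open subsets of a surface with an area form,
such that $\Sigma_0$ has genus at least $2$ and lies in every $\Sigma_i$. Let $B$ be a cube
with a smaller side than the $b_i$. Let $S$ be a compact connected surface with non-empty
boundary, of genus at most $r$, with $\Area(S)<\sum_{i=1}^r\Area(\Sigma_i)$. Then $S\times B$
embeds symplectically into
\[
(\Sigma_0\times G)\ \cup\ \bigcup_{i=1}^r(\Sigma_i\times b_i).
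\]
\end{proposition}

The third statement finds such regions in complete intersections. Let $C\subset\C^{e+1}$ be
the affine part of a smooth complete intersection curve of multidegree $(d_1,\dots,d_e)$ in
$\C P^{e+1}$, transversal to the hyperplane at infinity. For $\eta>0$ denote by $\eta C$ its
image under the dilation by $\eta$.

\begin{proposition}\label{prop:model}
Let $X,Y\subset N$ be generic complete intersections of dimensions $n\geq 2$ and $n-1$ and of
multidegrees
\[
(k_1,\dots,k_{c-e},k'_1,\dots,k'_e)\quad\text{and}\quad
(k_1,\dots,k_{c-e},\underbrace{m,\dots,m}_{e+1}),
\]
where $k'_i\geq md_i$ for all $i$. Assume that the ball of capacity $R$ embeds symplectically
into $Y^\circ$. Then for any $0<\tau<1$ and all sufficiently small $\eta>0$ the set
\[
T:=\Big\{(\zeta,z)\in\eta C\times\C^{n-1}\ \Big|\
m\pi|\zeta|^2+\frac{\pi|z|^2}{R}\leq\tau\Big\},
\]
with the form induced by $\omega_0$, embeds symplectically into $X^\circ$.
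\end{proposition}

These statements are proved in Sections~\ref{sec:shapes}, \ref{sec:cover} and \ref{sec:model},
respectively.

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:mainproof}

By Lemma~\ref{lem:unique} and rescaling, it suffices to prove the following claim for all
$n\geq2$.

\medskip
\noindent$(*_n)$ Given a shape $V\subset\R^{2n}$ and $v>\Vol(V)$, there is $d$ such that
$(V,\lambda\omega_0)$ embeds symplectically into $X^\circ$ whenever $X$ is a generic
$n$-dimensional complete intersection with $k(X)\geq d$ and $\lambda^nv\leq\Vol(X)$.
\medskip

We use induction on $n$. The claim $(*_{n-1})$ will be needed only for balls. For $n-1=1$ and
$V$ a disk it is clear, since a disk embeds into any connected surface of greater area.

Suppose that $(*_n)$ fails for some $V$ and $v$. Then there is a sequence of counterexamples
$(N,L,X,\lambda)$ with $k(X)\to\infty$. We omit the index of the sequence, and $o(1)$ refers to
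it. After passing to a subsequence and reordering the equations we are in one of two cases.

\begin{description}
\item[(A)] $k_c\to\infty$. Put $e=1$, $d_1=4$ and $m=\lfloor k_c/4\rfloor$.
\item[(B)] The degrees $k_i$ are bounded. Then the number of those greater than $1$ tends to
infinity, and we may assume that the last three are fixed numbers $d_1,d_2,d_3\geq2$. Put $e=3$
and $m=1$.
\end{description}

Fix a curve $C$ of multidegree $(d_1,\dots,d_e)$ as above and let $D=d_1\cdots d_e$. Its genus
$g$ satisfies $2g-2=D(\sum d_i-e-2)>0$, so $g\geq2$. For large $\varrho$ the surface
$C\cap\{|w|<\varrho\}$ is connected and of genus $g$, and its area is asymptotic to
$D\pi\varrho^2$.

Let $Y$ be as in Proposition~\ref{prop:model}, with $k'_1,\dots,k'_e$ the last $e$ degrees of
$X$. In both cases
\[
\frac{\deg Y}{\deg X}=\frac{k(Y)}{k(X)}=\frac{m^{e+1}}{k'_1\cdots k'_e}=(1+o(1))\frac mD ,
\]
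and so $k(Y)\to\infty$. By induction, $Y^\circ$ contains a ball of capacity $R$ with
\begin{equation}\label{eq:R}
R^{n-1}=(1+o(1))\deg Y=(1+o(1))\frac mD\deg X .
\end{equation}
On the other hand, $\lambda^n\leq\deg X/(n!\,v)$. As $\deg X\to\infty$, a comparison of the
exponents gives
\begin{equation}\label{eq:small}
\lambda/R\longrightarrow0 .
\end{equation}

Choose $S$ and $B$ by Theorem~\ref{thm:surface} and put $v':=\Area(S)\Vol(B)<v$. Let $S_\lambda$
be $S$ with the area form multiplied by $\lambda$, and let $B_\lambda=\sqrt\lambda\,B$. We will
embed $S_\lambda\times B_\lambda$ into $X^\circ$, which is a contradiction.

For $0<\tau<1$ define $c(\tau)$ by
\[
\int_{\{\pi|z|^2<\tau^2R\}\subset\C^{n-1}}\Big(\tau-\frac{\pi|z|^2}R\Big)\,d\Vol
=c(\tau)\frac{R^{n-1}}{n!}.
\]
This number does not depend on $R$, and $c(\tau)\to1$ as $\tau\to1$. Fix $\tau$ so that
\begin{equation}\label{eq:tau}
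\tau^{2-2n}\,v'/v<c(\tau).
\end{equation}
Take a grid in $\C^{n-1}$ whose side is $\tau^{-1}$ times the side of $B_\lambda$. Let
$b_1,\dots,b_r$ be those of its cubes that meet $\{\pi|z|^2<\tau^2R\}$, and put
\[
t_i:=\tau-\sup_{z\in b_i}\frac{\pi|z|^2}R,\qquad
\Sigma_i:=\{\zeta\in\eta C\mid m\pi|\zeta|^2<t_i\}.
\]
By \eqref{eq:small} the side of the grid is $o(\sqrt R)$. Hence $r\to\infty$, all $t_i$ are
eventually positive, and a Riemann sum together with \eqref{eq:R} gives
\[
\Vol(b_1)\sum_{i=1}^r\frac{Dt_i}m=(c(\tau)+o(1))\frac{DR^{n-1}}{m\,n!}
=(c(\tau)+o(1))\Vol(X).
\]
At the same time
\[
\Vol(b_1)\Area(S_\lambda)=\tau^{2-2n}\lambda^nv'\leq\tau^{2-2n}(v'/v)\Vol(X).
\]
By \eqref{eq:tau} we can fix a member of the sequence for which
$\Area(S_\lambda)<\sum Dt_i/m$ and $r$ exceeds the genus of $S$.

Now let $\eta\to0$. Each $\Sigma_i$ becomes connected and of genus $g$, and its area tends to
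$Dt_i/m$. Let $\Sigma_0$ be the smallest of the $\Sigma_i$. For small $\eta$,
Proposition~\ref{prop:cover} embeds $S_\lambda\times B_\lambda$ into $T$, and
Proposition~\ref{prop:model} embeds $T$ into $X^\circ$. \qed

\subsection{Proof of Theorem~\ref{thm:product}}
\label{sec:productproof}

We may assume that $\int_\Sigma\sigma=1$. Fix $v>\Vol(V)$, choose $S$, $B$ and $v'<v$ as above,
and choose $\tau<1$ with $\tau^{2-2n}v'/v<\tau$. By \cite[\S1.3.2, Thm.~3]{Sch}, sufficiently
thin ellipsoids fill a fraction of $Y$ arbitrarily close to $1$. So there is a closed ellipsoid
$E$ which embeds into $Y$ and has $\Vol(E)>\tau\Vol(Y)$.

Define $\lambda$ by $\lambda^nv=a\Vol(Y)$, take the same grid as above, and let $b_1,\dots,b_r$ be
its cubes meeting $\Int E$. As $a\to0$ we have $\lambda\to0$. Hence $r\to\infty$, and the closed
cubes eventually lie in a neighborhood of $E$ that embeds into $Y$. Moreover,
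\[
\Vol(b_1)\Area(S_\lambda)=\tau^{2-2n}(v'/v)\,a\Vol(Y)<a\Vol(E)\leq ra\Vol(b_1).
\]
Proposition~\ref{prop:cover}, with all $\Sigma_i=(\Sigma,a\sigma)$, shows that
$\nu\geq\Vol(V)/v$ for small $a$. Since $v>\Vol(V)$ was arbitrary, the theorem follows. \qed

\section{Embedding an arbitrary shape into a product}
\label{sec:shapes}

In this section we prove Theorem~\ref{thm:surface}. We write $\R^{2n}=\R^2\times\R^{2n-2}$. On
$\R^2$ we use the polar coordinates $u=\pi(x^2+y^2)$ and $\theta\in\R/\Z$, so that
$dx\wedge dy=du\wedge d\theta$. Points of $\R^{2n-2}$ are denoted by $z$, and functions of $z$
are integrated with respect to the Lebesgue measure.

\subsection{Horizontal forms and curvature}

Let $(P,\sigma)$ be a surface with an area form and $B\subset\R^{2n-2}$ an open set. A
{\bf horizontal form} on $P\times B$ is a finite sum $\cA=\sum f_i\gamma_i$, where the $f_i$ are
functions on $B$ and the $\gamma_i$ are $1$-forms on $P$. Its {\bf curvature} is
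\[
\Curv(\cA):=\sum_if_i\,d\gamma_i-\sum_{i<j}\{f_i,f_j\}\,\gamma_i\wedge\gamma_j,
\]
where $\{f,g\}=\sum_l(f_{x_l}g_{y_l}-f_{y_l}g_{x_l})$. It is a $2$-form on $P$ depending on
$z\in B$.

\begin{lemma}\label{lem:curv}
If $\sigma+\Curv(\cA)>0$ for all $z\in B$, then $\sigma+\omega_0+d\cA$ is a symplectic form on
$P\times B$.
\end{lemma}

\begin{proof}
We have $(\sum df_i\wedge\gamma_i)^2=-2\sum_{i<j}df_i\wedge df_j\wedge\gamma_i\wedge\gamma_j$ and
$(n-1)\,df\wedge dg\wedge\omega_0^{n-2}=\{f,g\}\,\omega_0^{n-1}$. Therefore
\[
(\sigma+\omega_0+d\cA)^n=n\,(\sigma+\Curv(\cA))\wedge\omega_0^{n-1}.\qedhere
\]
\end{proof}

\subsection{Draining the complement of a shape}

Choose an open disk $Q\subset\R^2$ and an open cube $B_1\subset\R^{2n-2}$, both centered at the
origin, such that $V\subset Q\times B_1$. The open set
\[
U:=(Q\times B_1)\setminus V
\]
is connected. This follows from the Mayer--Vietoris sequence of the covering of $\R^{2n}$ by the
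connected open sets $Q\times B_1$ and $\R^{2n}\setminus V$.

\begin{lemma}\label{lem:tube}
For any $\delta>0$ there exist an open cube $b\subset B_1$, an open disk $Q'\Subset Q$ centered at
the origin, a surface $(P,\sigma_P)$ containing $\R^2\setminus Q'$, and a symplectic embedding
$\iota:P\times b\to\R^{2n}\setminus V$, with the following properties.
\begin{description}
\item[(a)] $\iota$ is the identity on $(\R^2\setminus Q')\times b$.
\item[(b)] The surface $P^{in}:=P\setminus(\R^2\setminus Q)$ is connected, and
$\iota(P^{in}\times b)\subset U$.
\item[(c)] $\Area(P^{in})\Vol(b)>\Vol(U)-\delta$.
\end{description}
\end{lemma}

\begin{proof}
Choose a connected open set $U'\Subset U$ with $\Vol(U')>\Vol(U)-\delta$ whose projection to
$\R^{2n-2}$ is not contained in the projection of $V$. Take a grid in $\R^{2n}$ of side $\ell$, so
fine that the closures of its cubes meeting $U'$ lie in $U$. Each of these cubes is the product of a
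square $q\subset\R^2$ and a cube in $\R^{2n-2}$. Subdivide the second factors into open cubes $b_j$
of a common small side $\epsilon$. We obtain boxes $q\times b_j$, which we call {\bf cells}. Any two
cells are joined by a chain of cells with common faces of codimension one.

For small $\epsilon$ one of the $b_j$ misses the projection of $V$; call it $b$. For each other $b_j$
let $P_j\subset\R^2$ be the interior of the union of the closed squares $\overline q$ such that
$q\times b_j$ is a cell. For $b_j=b$ put $P_j=\R^2$. The {\bf sheets} $P_j\times b_j$ are pairwise
disjoint and miss $V$. We now join them by bands.

Consider a pair of adjacent cells $q\times b_j$ and $q\times b_k$, with $b_k=b_j+\mathbf e$, where
$\mathbf e$ is $\epsilon$ times a coordinate vector. Define the type of the pair to be the direction
of $\mathbf e$ together with the parity of the position of $b_j$ in this direction. There are $4n-4$
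types, and a cell belongs to at most one pair of each type. In every $q$ choose $4n-4$ disjoint closed
rectangles, one for each type, of width $\ell/2$ and height $6\epsilon^2/\ell$.

Let $I\times J\subset q$ be the rectangle assigned to the type of our pair. Remove it from $P_j$ and from
$P_k$. Let $J'$ be the open interval of length $\epsilon^2/\ell$ with the same center as $J$. Choose
$\gamma:I\to[0,1]$, equal to $0$ near the left end and to $1$ near the right end, with
$|\gamma'|\leq4/\ell$. Denoting the center of $b_j$ by $z_j$, consider the map
\[
I\times J'\times b_j\to\R^{2n},\qquad
(x,y,z)\mapsto\big(x,\ y-\gamma'(x)\,\omega_0(\mathbf e,z-z_j),\ z+\gamma(x)\mathbf e\big).
\]
It is injective. It is also symplectic, because the two extra terms
$\pm\gamma'(x)\,dx\wedge\omega_0(\mathbf e,dz)$ in the pull-back of the symplectic form cancel. The
shift in $y$ is at most $2\epsilon^2/\ell$, so the image lies in
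$I\times J\times\Int(\overline b_j\cup\overline b_k)\subset U$. Near the left end of $I$ the map is the
inclusion, and near the right end it is the translation by $\mathbf e$. Thus it is a band that joins the
two sheets smoothly. Bands of different pairs are disjoint from each other and from what remains of the
sheets.

Let $P$ be the surface obtained from the disjoint union of the $P_j$ by removing the rectangles and
attaching the strips $I\times J'$, for all the pairs. Identify each $b_j$ with $b$ by a translation. The
sheets and the bands then form a symplectic embedding $\iota$ of $P\times b$. Property (a) holds if $Q'$
contains all the rectangles, and (b) holds since any two cells are joined by a chain. The cells cover
$U'$ up to measure zero, and the rectangles take away a fraction $O(\epsilon^2)$ of their volume. This
gives (c) for small $\epsilon$.
\end{proof}

\begin{lemma}\label{lem:drain}
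For any $\delta>0$ there exist a function $h\geq0$ with compact support in $B_1$ and a $1$-form $\beta$
on $\R^{2n}$ such that:
\begin{description}
\item[(a)] $\int h>\Vol(U)-\delta$;
\item[(b)] $\beta=0$ near $V$, and $\beta=h(z)\,d\theta$ outside $Q\times B_1$;
\item[(c)] $\omega_0-s\,d\beta$ is symplectic for all $s\in[0,1]$.
\end{description}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:tube}. Choose $A<\Area(P^{in})$ and a function $0\leq h\leq A$ with compact support
in $b$ so that (a) holds. Choose a $2$-form $\mu\geq0$ with compact support in $P^{in}$ such that
$\int\mu=1$ and $A\mu<\sigma_P$.

Let $\chi(u)$ be a function on $\R^2\setminus Q'$ which is $0$ near $\partial Q'$ and $1$ on a neighborhood
of $\R^2\setminus Q$. Extend $\chi\,d\theta$ by zero to $P$. Its differential has compact support in $P^{in}$
and integral $1$. Since $P^{in}$ is connected, we can add to $\chi\,d\theta$ a form with compact support in
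$P^{in}$ and get a form $\kappa$ with $d\kappa=\mu$.

The support of $\iota_*(h\kappa)$ is closed in $\R^{2n}$ and misses $V$. Let $\beta$ be the extension of this
form by zero. Property (b) is clear. Property (c) follows from Lemma~\ref{lem:curv}, as
$\sigma_P-sh\mu>0$.
\end{proof}

\subsection{Closing up over a surface of high genus}

\begin{lemma}\label{lem:cap}
Let $B\subset\R^{2n-2}$ be an open cube and let $a>0$. Let $K_p$, $p\in[0,1]$, be a smooth family of functions
supported in a fixed compact subset of $B$. Assume that $K_p=0$ for $p$ near $0$ and that
$\int K_p<a\Vol(B)$ for all $p$. Then there exist a compact connected surface $(W,\sigma)$ of area $a$ with
two boundary circles $\partial_\pm W$, and a smooth family of horizontal forms $\cA_p$ on $W\times B$ with
$\cA_0=0$, such that:
\begin{description}
\item[(a)] $\sigma+\omega_0+d\cA_p$ is symplectic for all $p$;
\item[(b)] $\cA_p=0$ near $\partial_+W\times B$ and for $z$ outside a fixed compact subset of $B$;
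\item[(c)] near $\partial_-W$ there are collar coordinates $u\geq0$, $\theta\in\R/\Z$ in which
$\sigma=du\wedge d\theta$ and $\cA_p=K_p\,d\theta$.
\end{description}
\end{lemma}

\begin{proof}
Choose a function $0\leq\rho\leq1$ with compact support in $B$ and a number $0<a'<a$ such that
$c_p:=\int K_p/\int\rho\leq a'$ for all $p$. From now on we omit the index $p$.

The function $K-c\rho$ has integral zero. By the Poincar\'e lemma with compact supports it is the divergence
of a vector field which depends linearly on it and is supported in a fixed compact subset of $B$. A partial
derivative is, up to sign, the Poisson bracket with a coordinate function. Cutting off the coordinate functions,
we obtain
\[
K-c\rho=\sum_{i=1}^{2n-2}w_i,\qquad w_i=-\{F_i,G_i\},
\]
where $F_i,G_i$ are smooth in $p$ and supported in a fixed compact subset of $B$, and $F_i=0$ whenever $K=0$.
Multiply the $G_i$ by a function of $p$ which vanishes at $p=0$ and equals $1$ whenever $K_p\neq0$. Then all the
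functions $F_i,G_i,w_i$ vanish at $p=0$.

Let $W_1$ be a compact connected oriented surface of genus $2n-2$ with two boundary circles. Choose on it:
\begin{itemize}
\item closed $1$-forms $\alpha_i,\alpha'_i$ supported in the $i$-th handle, with
$\int\alpha_i\wedge\alpha'_i=1$, the handles being pairwise disjoint and lying in the interior;
\item a $2$-form $\mu\geq0$ supported in the interior with $\int\mu=1$, and an area form $\sigma_1>a'\mu$ of total
area $a$, written as $du\wedge d\theta_1$ in collar coordinates $u\geq0$, $\theta_1\in\R/\Z$ near $\partial_-W_1$;
\item $1$-forms $\kappa_i$ supported in the interior with $d\kappa_i=\mu-\alpha_i\wedge\alpha'_i$;
\item a $1$-form $\kappa$, equal to $d\theta_1$ near $\partial_-W_1$ and to $0$ near $\partial_+W_1$, with
$d\kappa=-\mu$.
\end{itemize}
The forms $\kappa_i$ and $\kappa$ exist because the prescribed differentials have the integrals required by Stokes'
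theorem. For a positive integer $k$ put
\[
\cA':=\frac1{\sqrt k}\sum_i(F_i\alpha_i+G_i\alpha'_i)+\frac1k\Big(K\kappa+\sum_iw_i\kappa_i\Big).
\]
Uniformly on $W_1\times B$ and in $p$,
\begin{align*}
\Curv(\cA')&=\frac1k\Big(\sum_iw_i\,\alpha_i\wedge\alpha'_i-K\mu
+\sum_iw_i(\mu-\alpha_i\wedge\alpha'_i)\Big)+O(k^{-3/2})\\
&=-\frac1k\,c\rho\,\mu+O(k^{-3/2}).
\end{align*}
Since $c\rho\mu\leq a'\mu<\sigma_1$, we can fix $k$ so large that $\sigma_1/k+\Curv(\cA')>0$.

Let $W\to W_1$ be the cyclic covering of degree $k$ defined by a class in $H^1(W_1,\Z)$ that takes the value $1$
on $\partial_-W_1$. Both boundary circles have connected preimages. Let $\sigma$ and $\cA$ be the pull-backs of
$\sigma_1/k$ and $\cA'$. Then $W$ has area $a$. Property (a) follows from Lemma~\ref{lem:curv}, (b) is clear, and
(c) holds with $\theta=\theta_1/k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:surface}}

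We will glue the drained box to $W\times B$. To recognize the result as a product, we join it to a product by a path
of cohomologous symplectic forms. The box cannot be first inflated and then drained, since before draining it has too
much volume. Instead we drain a very small copy of it and then let that copy grow.

Choose $\delta>0$ with $v_1:=\Vol(V)+2\delta<v$, and take $h$ and $\beta$ from Lemma~\ref{lem:drain}. Let $B$ be an
open cube centered at the origin and containing $\overline B_1$. Choose a function $f\geq0$ with compact support in
$B$ such that $f=\Area(Q)$ on $B_1$ and $\int f<\Vol(Q\times B_1)+\delta$. Then
\begin{equation}\label{eq:net}
\int(f-h)<v_1 .
\end{equation}
For $0<t\leq1$ put $f_t(z)=t^2f(z/t)$ and $h_t(z)=t^2h(z/t)$, and let $\beta_t$ be $t^2$ times the push-forward of
$\beta$ under the dilation of $\R^{2n}$ by $t$. The forms $\omega_0-s\,d\beta_t$, $s\in[0,1]$, are symplectic.
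Moreover, $\beta_t=h_t\,d\theta$ outside $tQ\times tB_1$, and $f_t=\Area(tQ)$ on $tB_1$. Fix $0<t_0<1$ with
$t_0^{2n}\int f<v_1$.

Let $\Delta=\{u\leq\epsilon\}\subset\R^2$, where $\epsilon\Vol(B)<v-v_1$. Fix a non-decreasing function
$\chi:[0,\epsilon]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $\epsilon$. Any function $F\geq0$ on $B$ defines an
embedding
\[
E_F:\Delta\times B\to\R^{2n},\qquad(u,\theta,z)\mapsto(u+\chi(u)F(z),\ \theta,\ z),
\]
with image $\{z\in B,\ u\leq\epsilon+F(z)\}$. We have
\begin{equation}\label{eq:block}
E_F^*(\omega_0-s\,d\beta_t)=\omega_0+d\Lambda,\qquad
\Lambda:=\chi F\,d\theta-s\,E_F^*\beta_t ,
\end{equation}
and this is a symplectic form on $\Delta\times B$. Let $(F,s,t)$ run through the following three stages:
\begin{description}
\item[(1)] $s=0$, $t=t_0$, and $F$ goes linearly from $0$ to $f_{t_0}$;
\item[(2)] $F=f_{t_0}$, $t=t_0$, and $s$ goes from $0$ to $1$;
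\item[(3)] $s=1$, $F=f_t$, and $t$ goes from $t_0$ to $1$.
\end{description}
Parametrize this path smoothly by $p\in[0,1]$, keeping it constant near $p=0$, and denote the corresponding forms
$\Lambda$ by $\Lambda_p$.

The map $E_{f_t}$ sends a fixed neighborhood of $\partial\Delta\times B$ outside $tQ\times tB_1$. Hence, at all three
stages,
\[
\Lambda_p=K_p\,d\theta\quad\text{near }\partial\Delta\times B,\qquad K_p:=F-sh_t .
\]
The forms $\Lambda_p$ and the functions $K_p$ vanish for $z$ outside a fixed compact subset of $B$. We have
$\int K_p<v_1$ for all $p$. At the first two stages this follows from the choice of $t_0$. At the third stage
$\int K_p=t^{2n}\int(f-h)$, and it follows from \eqref{eq:net}.

Apply Lemma~\ref{lem:cap} with $a=v_1/\Vol(B)$. Let $S$ be obtained by gluing $\Delta$ to $W$ along $\partial_-W$,
using the collar coordinates, and let $\sigma_S$ be its area form. Then
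$\Area(S)\Vol(B)=\epsilon\Vol(B)+v_1<v$. The forms $\Lambda_p$ and $\cA_p$ fit together into a smooth family of $1$-forms
$\widehat\Lambda_p$, supported in a fixed compact subset of $\Int S\times B$, with $\widehat\Lambda_0=0$. All the forms
\[
\Omega_p:=\sigma_S+\omega_0+d\widehat\Lambda_p
\]
are symplectic. By Moser's theorem, $(\Int S\times B,\Omega_1)$ is symplectomorphic to the product
$(\Int S\times B,\Omega_0)$.

Finally, $E_f(\Int\Delta\times B)$ contains $Q\times B_1\supset V$, and $\beta$ vanishes near $V$. By \eqref{eq:block},
$E_f^{-1}$ is a symplectic embedding of $V$ into $(\Int S\times B,\Omega_1)$. \qed

\section{Obtaining high genus from genus two}
\label{sec:cover}

The following construction is a geometric counterpart of a principle of \cite{BIP}: many commutators can be replaced by
two if there is enough room to displace their supports.

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
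Let $B_i\Subset b_i$ be the translate of $B$ concentric with $b_i$. There is a Hamiltonian diffeomorphism $\phi$ with
compact support in $G$ that maps $B_i$ onto $B_{i+1}$ by a translation, for every $i<r$. This is a standard
construction, going back to Katok \cite{Kat}. Namely, two adjacent cubes of the grid differ by a translation in one of
the symplectic coordinate planes, and there they project to two halves of a rectangle. By Moser's theorem, some
compactly supported area-preserving diffeomorphism of the open rectangle interchanges the projections of the two smaller
cubes by translations. Like every compactly supported area-preserving diffeomorphism of a disk, it is Hamiltonian.
Multiply its Hamiltonian by a cut-off function of the remaining variables which equals $1$ near the smaller cubes. The
new flow interchanges these two cubes and fixes all the other $B_i$. The family is face-connected, so such
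transpositions generate all permutations.

Choose a thin annulus $A=[0,\epsilon]\times\R/\Z\subset\Sigma_0$, with the area form $dx\wedge dy$, around a
non-separating curve. Then every $\Sigma_i\setminus A$ is connected and has genus at least $1$. Write $\phi$ as the end
point of a Hamiltonian flow $\phi_x$, $x\in[0,\epsilon]$, whose vector field $\xi_x$ satisfies
$\omega_0(\xi_x,\cdot)=-dH_x$, with $H_x=0$ for $x$ near $0$ and $\epsilon$. The map
\[
\Phi(x,y,z)=\big(x,\ y+H_x(\phi_x(z)),\ \phi_x(z)\big)
\]
is a symplectomorphism of $A\times G$. It is the identity near $x=0$ and equals $\mathrm{id}\times\phi$ near
$x=\epsilon$.

Take the disjoint union of the surfaces $\Sigma_i\setminus\Int A$, $1\leq i\leq r$, and of copies $A_1,\dots,A_{r-1}$ of
$A$. Glue $A_i$ to the $i$-th surface along $\{x=0\}$ and to the $(i+1)$-st along $\{x=\epsilon\}$. The interior
$\widetilde\Sigma$ of the result is connected, has genus at least $r$, and has area $\sum\Area(\Sigma_i)-\epsilon$. Map
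$(\Sigma_i\setminus\Int A)\times B$ onto $(\Sigma_i\setminus\Int A)\times B_i$ by the translation. Map $A_i\times B$
onto $\Phi(A\times B_i)$ by the translation followed by $\Phi$. These maps fit together into a symplectic embedding of
$\widetilde\Sigma\times B$ into the required set.

For small $\epsilon$ we have $\Area(S)<\Area(\widetilde\Sigma)$. Then $\widetilde\Sigma$ contains a compact subsurface
diffeomorphic to $S$ and of the same area. By Moser's theorem it is symplectomorphic to $S$.
\end{proof}

\section{A model region in a complete intersection}
\label{sec:model}

In this section we prove Proposition~\ref{prop:model}. Let $N'\subset N$ be a generic complete intersection of
multidegree $(k_1,\dots,k_{c-e})$, so that $\dim_\C N'=n+e$; if $c=e$, then $N'=N$. By Lemma~\ref{lem:unique} we may assume
that $Y$ is cut out in $N'$ by sections $s_0,\dots,s_e$ of $L^m$. By the same lemma we are free to choose the equations of
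$X$ and the K\"ahler form on it.

Put $d^c=\frac{\sqrt{-1}}{4\pi}(\overline\partial-\partial)$, so that $d^c|w|^2=\lambda_0/\pi$. Choose a Hermitian metric on
$L$ whose curvature is a K\"ahler form $\omega$. On the affine manifold $N'\setminus Z$ we have $\omega=dd^c\phi$, where
$\phi=-\log|s_\infty|^2$. The holomorphic map
\[
\mathbf w:=(s_0/s_\infty^m,\dots,s_e/s_\infty^m):N'\setminus Z\to\C^{e+1}
\]
is a submersion along its zero set $Y^\circ$. For $0<t\leq1$ put
\[
E_t:=\Big\{(\zeta,z)\in\C^{e+1}\times\C^{n-1}\ \Big|\ m\pi|\zeta|^2+\frac{\pi|z|^2}R<t\Big\}.
\]

\subsection{An ellipsoid in the ambient manifold}

The next lemma is a version, in higher codimension, of Opshtein's ellipsoids \cite{Op} in Biran's disk bundles
\cite{Bi2}; compare also \cite{WN}. In addition we need to keep track of the map $\mathbf w$.

\begin{lemma}\label{lem:ellipsoid}
For any $t<1$ there exist a K\"ahler form $\omega'$ on $N'$ cohomologous to $\omega$, a symplectic embedding
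$j:E_t\to(N'\setminus Z,\omega')$, a number $\epsilon>0$, and a smooth function $F:E_1\to\C$, such that
$\mathbf w\circ j=\epsilon\,e^F\zeta$ and $\mathbf w$ is a submersion on $j(E_t)$.
\end{lemma}

\begin{proof}
Let $U\Subset Y^\circ$ be the interior of the given ball, with Darboux coordinates $y\in\C^{n-1}$, $\pi|y|^2<R$. (They
need not be holomorphic.) On $U$ we have $d^c\phi=\lambda_0(y)+dh$ for some function $h$. On the complex manifold
$U\times\C^{e+1}$ consider the strictly plurisubharmonic function
\[
\psi(y,w):=\frac1m\log\big(e^{m\phi(y)}+|w|^2\big).
\]
Put $\xi=e^{-m\phi(y)/2}w$. For real functions $\varrho$ and $\alpha$ one has
$\lambda_0(\varrho e^{\sqrt{-1}\alpha}w)=\varrho^2\big(\lambda_0(w)+\frac12|w|^2d\alpha\big)$. Therefore
\[
d^c\psi=\frac{\lambda_0(y)+dh+\lambda_0(\xi)/(\pi m)}{1+|\xi|^2}.
\]
The formulas
\[
\zeta=\frac{e^{-2\pi\sqrt{-1}\,mh(y)}\,\xi}{\sqrt{\pi m(1+|\xi|^2)}},\qquad
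z=\frac y{\sqrt{1+|\xi|^2}}
\]
define a diffeomorphism $\Theta:U\times\C^{e+1}\to E_1$, and
\[
\Theta^*\big(\lambda_0(\zeta)+\lambda_0(z)\big)
=\frac{\lambda_0(\xi)/(\pi m)-|\xi|^2dh+\lambda_0(y)}{1+|\xi|^2}=d^c\psi-dh .
\]
Hence $\Theta^*\omega_0=dd^c\psi$. The formula for $\zeta$ also shows that $w\circ\Theta^{-1}=e^F\zeta$ for a smooth
function $F$ on $E_1$.

It remains to place a large compact part of $U\times\C^{e+1}$ in $N'$. For $\epsilon>0$ put
\[
\omega_\epsilon:=\omega+\frac1m\,dd^c\log\Big(1+\epsilon^{-2}\sum_i|s_i|^2\Big).
\]
On $N'\setminus Z$ this form has the potential $\frac1m\log(e^{m\phi}+\epsilon^{-2}|\mathbf w|^2)$, which is strictly
plurisubharmonic because $\phi$ is. The same argument works in any local trivialization of $L$. So $\omega_\epsilon$ is a
K\"ahler form on $N'$, cohomologous to $\omega$.

By the Docquier--Grauert theorem \cite{DG}, a closed complex submanifold of a Stein manifold is a holomorphic retract of a
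neighborhood. Let $\mathbf r$ be such a retraction onto $Y^\circ\subset N'\setminus Z$. Then $(\mathbf r,\mathbf w)$ maps a
neighborhood of $\overline U$ biholomorphically onto a neighborhood of $\overline U\times0$ in $Y^\circ\times\C^{e+1}$. Set
$\Psi_\epsilon(y,w):=(\mathbf r,\mathbf w)^{-1}(y,\epsilon w)$. For small $\epsilon$ this holomorphic embedding is defined near
any given compact subset of $U\times\C^{e+1}$, and $\Psi_\epsilon^*\omega_\epsilon=dd^c\psi_\epsilon$, where
\[
\psi_\epsilon=\frac1m\log\big(e^{m\phi\circ\Psi_\epsilon}+|w|^2\big).
\]
As $\epsilon\to0$, $\psi_\epsilon$ tends to $\psi$ with all derivatives on compact sets.

Choose a function $\chi$ with compact support in $U\times\C^{e+1}$ which equals $1$ on $\Theta^{-1}(E_t)$. For small $\epsilon$
the form
\[
\omega':=\omega_\epsilon+dd^c\big((\chi\cdot(\psi-\psi_\epsilon))\circ\Psi_\epsilon^{-1}\big)
\]
is K\"ahler, and $j:=\Psi_\epsilon\circ\Theta^{-1}$ has the required properties.
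\end{proof}

\subsection{Proof of Proposition~\ref{prop:model}}

Apply Lemma~\ref{lem:ellipsoid} with some $t\in(\tau,1)$. Let $P_1,\dots,P_e$ be polynomials of degrees $d_1,\dots,d_e$ that
cut out $C$ transversally. Since $k'_i\geq md_i$, the expressions
\begin{equation}\label{eq:equations}
s_\infty^{k'_i}\,P_i\Big(\frac{\mathbf w}{\epsilon\eta}\Big),\qquad i=1,\dots,e,
\end{equation}
are polynomials in $s_\infty,s_0,\dots,s_e$, and so they define sections of $L^{k'_i}$ over $N$. Let $X_\eta\subset N'$ be their
common zero set. It may be singular, but it is cut out transversally in $j(E_t)$, and
\[
j^{-1}(X_\eta)=\{(\zeta,z)\in E_t\mid e^F\zeta\in\eta C\}.
\]

We first get rid of the factor $e^F$. Choose a function $\chi$ with compact support in $E_t$ which equals $1$ near
$\overline E_\tau$. For $p\in[0,1]$ put
\[
g_p:=e^{(1-p\chi)F},\qquad M_p:=\{(\zeta,z)\in E_t\mid g_p\zeta\in\eta C\}.
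\]
Thus $M_0=j^{-1}(X_\eta)$, while $M_1$ contains a neighborhood of $T$ in $\eta C\times\C^{n-1}$. We claim that for small $\eta$
every $M_p$ is a transversally cut out symplectic submanifold of $E_t$.

For $w\in C$ let $\Pi_w$ be the orthogonal projection of $\C^{e+1}$ onto $(T_wC)^\perp$. The function $|\Pi_ww|$ is bounded on
$C$. Indeed, by transversality at infinity each end of $C$ has a parametrization $w(x)=a_1x+a_0+a_{-1}x^{-1}+\cdots$ for large
$x\in\C$, and $w-x\,w'(x)$ is bounded. Take a point of $M_p$ and put $w=g_p\zeta/\eta\in C$. At this point
\[
g_p^{-1}\,\Pi_w\circ d(g_p\zeta)=\Pi_w\circ d\zeta+\eta\,(\Pi_ww)\,g_p^{-2}dg_p
=\Pi_w\circ d\zeta+O(\eta),
\]
uniformly in the point and in $p$. The map $\Pi_w\circ d\zeta$ is an orthogonal projection whose kernel is the complex subspace
$T_wC\times\C^{n-1}$. For small $\eta$ the left-hand side is therefore surjective onto $(T_wC)^\perp$, and its kernel is
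uniformly close to a complex subspace, hence symplectic. This proves the claim.

The restriction of $\omega_0$ to the total space of the family $\{M_p\}$ has a one-dimensional kernel transversal to the
fibers, and the parallel transport along this kernel is symplectic. The family is constant outside a compact set, so the
transport is defined for all $p$. Hence $M_1$ is symplectomorphic to $M_0$, and $T$ embeds symplectically into
$(X_\eta\cap j(E_t),\omega')$.

Finally, deform the equations \eqref{eq:equations} along a short segment all of whose other points define generic complete
intersections. Such a segment exists by Bertini's theorem. Near the compact image of $T$ the zero sets form a smooth family of
complex submanifolds of $(N'\setminus Z,\omega')$. Symplectic parallel transport for a short time moves a neighborhood of this
image into $(X^\circ,\omega'|_{X^\circ})$ for a generic $X$ of the required multidegree. By Lemma~\ref{lem:unique}, this finishes
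the proof. \qed

\end{document}
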